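\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\MC{\operatorname{MC}}
\newcommand\eps{\varepsilon}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\bc{\mathbf c}
\newcommand\bx{\mathbf x}
\newcommand\bX{\mathbf X}
\newcommand\ip[1]{\langle #1\rangle}
\newcommand\HS{\mathrm{HS}}
\newcommand\tg{\tau^{\mathrm{gr}}}
\newcommand\tn{\tau^{\mathrm{ng}}}
\newcommand\ts{\tau^{\mathrm{sm}}}
\newcommand\pto{\overset{\mathrm p}{\to}}
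\newcommand\dto{\overset{\mathrm d}{\to}}

\begin{document}

\title[The critical window with independent edges]
{Universality of the critical window in random graphs with independent edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limit of the critical components of a random graph
with independent edges, assuming that the matrix of edge intensities has a
spectral gap and that no single vertex dominates. No symmetry, product
structure or limiting kernel is required. Apart from one degenerate case, the
limits are the multiplicative coalescents of Aldous and Limic, Brownian or
heavy-tailed, with parameters determined by a single vector.

In particular, bond percolation on every sequence of regular expanders whose
degrees tend to infinity, however slowly, has exactly the critical window of
the Erd\H os--R\'enyi graph. We also obtain the window for power-law kernels
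that are not of rank one. Finally, we settle the two conjectures of
Bollob\'as, Janson and Riordan on the size of the giant component: their
formula for its initial slope is true, while analyticity can fail.
\end{abstract}

\maketitle

\section{Introduction}

Erd\H os and R\'enyi \cite{ER} discovered that $G(n,p)$ acquires a giant
component as $np$ passes $1$. Bollob\'as \cite{B} and \L uczak \cite{L} showed
that the change takes place in a window $np=1+O(n^{-1/3})$, in which the
largest components have order $n^{2/3}$, and Aldous \cite{A} found the joint
limit law of their sizes.

Bollob\'as, Janson and Riordan \cite{BJR} extended the first of these results
to inhomogeneous graphs $G(n,\kappa)$ defined by a kernel $\kappa$: the
transition occurs when the integral operator $T_\kappa$ has norm $1$. They
introduced kernels because the graph $G(n,(p_{ij}))$ with arbitrary edge
probabilities appeared too general to analyze. Their theory describes
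components of linear size, and does not reach the window.

The window has since been studied one class of models at a time. For kernels
of rank one, Aldous and Limic \cite{AL}, Bhamidi, van der Hofstad and van
Leeuwaarden \cite{BHL1,BHL2} and Turova \cite{T} obtained Aldous' limit when
the degrees have a finite third moment, and different limits for heavier
tails. Finitely many types were treated by Bhamidi, Broutin, Sen and Wang
\cite{BBSW}; see also Hu and Sun \cite{HS}. Baslingker, Bhamidi, Broutin, Sen
and Wang \cite{BBBSW} proved Erd\H os--R\'enyi behaviour for weighted graphs
converging suitably to a kernel in $L^3$. The papers \cite{BBSW,BBBSW} also
give metric limits, which we do not consider.

A second line of work concerns percolation on a given sparse graph, where
there is no kernel. The order of the critical components was found under
mean-field conditions by Borgs, Chayes, van der Hofstad, Slade and Spencer
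\cite{BCHSS} and by Nachmias \cite{N}. Blanc-Renaudie, Broutin and Nachmias
\cite{BBN}, building on van der Hofstad and Nachmias \cite{HN}, obtained the
scaling limit for the hypercube. These results concern vertex-transitive
graphs. For the threshold on graphs without symmetry, see Frieze, Krivelevich
and Martin \cite{FKM}, Bollob\'as, Borgs, Chayes and Riordan \cite{BBCR}, and
Christoph, Morawski and Wigderson \cite{CMW}.

Here we work directly with $G(n,(p_{ij}))$. We shall
\begin{itemize}
\item prove one limit theorem for the window, covering the Brownian and
heavy-tailed cases together, under three simple conditions on the matrix;
\item identify its parameters for regular expanders, dense graphs and
power-law kernels; and
\item settle the two conjectures at the end of \cite[Section 15]{BJR}.
\end{itemize}
A useful example to keep in mind is percolation on an arbitrary $d$-regular
expander with $d=\log\log n$. Short cycles move its critical point by far more
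than the width of the window, and may do so differently in different parts of
the graph.

Our overall plan is that of \cite{BBSW,BBN}: stop just below the window, and
show that from then on components merge at rates proportional to the products
of their weights. The differential and tree-graph inequalities are due to
Aizenman and Newman \cite{AN}. Treating the two-point function as an operator
follows Hutchcroft \cite{H}, separating short and long connections follows
\cite{HN}, and the green vertices of Section~\ref{Srates} are the usual ghost
field \cite{AB}.

There are two main new ingredients. The first is Lemma~\ref{Lstruct}. Each row
of the long-range part of the two-point function is non-negative and almost
subharmonic, so the spectral gap makes it almost parallel to the Perron
vector. This gives an entrywise bound of rank one without symmetry or a lace
expansion. The second is Lemma~\ref{Lrates}. The error in the merging rates is
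inherited from earlier times, when it is smaller, and this turns an
approximate product formula into an asymptotically exact one.

Sections \ref{Smodel}--\ref{Sex} contain the definitions, results and
examples. In Sections \ref{Stwo} and \ref{Sapproach} we follow the two-point
function up to the window. Sections \ref{Sweights} and \ref{Srates} describe
the components there, and Section~\ref{Swindow} completes the proof of the
main theorem. Section~\ref{Sconj}, on the two conjectures, can be read
independently.

\section{The model}\label{Smodel}

For each $n$, let $A=(a_{xy})$ be a symmetric non-negative matrix indexed by
$V=[n]$, with zero diagonal and largest eigenvalue $1$. Let $\psi\ge0$ be a
corresponding eigenvector with $\|\psi\|_2=1$. Edges between $x$ and $y$
arrive in independent Poisson processes of rates $a_{xy}$, and $G_t$ is the
multigraph at time $t$. Thus $x$ and $y$ are adjacent with probability
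$1-e^{-ta_{xy}}$, and every $G(n,(p_{ij}))$ with all $p_{ij}<1$ arises in this
way.

Vector norms use counting measure, so $\|f\|_3\le\|f\|_2\le\|f\|_{3/2}$.
Products of vectors, and inequalities between vectors or matrices, are
entrywise. For matrices, $X_x$ is row $x$, $X\circ Y$ is the entrywise product,
and $\|X\|$ and $\|X\|_\HS$ are the operator and Hilbert--Schmidt norms. We
write $f(\cC)=\sum_{x\in\cC}f_x$, and call $\psi(\cC)$ the \emph{weight} of
$\cC$.

We assume that there are constants $\beta,\gamma\in(0,1)$ such that
\begin{itemize}
\item[(A1)] the second largest eigenvalue of $A$ is at most $1-\gamma$;
\item[(A2)] $\eps:=\max_x\|A_x\|_2\to0$;
\item[(A3)] $\|\psi\|_\infty\le n^{-\beta}$.
\end{itemize}
Since $\|\psi\|_\infty\le\eps$, condition (A3) is automatic if
$\eps\le n^{-\beta}$. Bipartite matrices and unbounded expected degrees are
allowed.

\subsection{The multiplicative coalescent}
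Let $\bc=(c_1\ge c_2\ge\dots)$ be non-negative with $b:=1-\sum_jc_j^3\ge0$.
Call $\bc$ \emph{admissible} if $b>0$ or $\sum_jc_j^2=\infty$. Let $W$ be a
standard Brownian motion and $E_j$ exponential variables of rates $c_j$, all
independent. For admissible $\bc$, let $\bX^{\bc}(\lambda)\in\ell^2$ be the
decreasing sequence of the lengths of the excursions of
\[
 s\mapsto\sqrt b\,W(s)+\lambda s-\tfrac12bs^2
 +\sum_j\bigl(c_j\mathbf 1[E_j\le s]-c_j^2s\bigr)
\]
above its running minimum. Then $\bX^{\mathbf0}(\lambda)$ is Aldous' limit for
$G(n,p)$.

For a finite decreasing sequence $\bx$ of masses, put $\sigma_p=\sum_ix_i^p$.
Join each pair $i,j$ independently with probability $1-e^{-qx_ix_j}$, and let
$\MC(\bx,q)$ list the masses of the components in decreasing order.

\begin{proposition}[{Aldous and Limic \cite[Proposition 7]{AL}}]\label{PAL}
Let $\bc$ be admissible. Suppose that $\bx=\bx^{(n)}$ satisfies $\sigma_2\to0$,
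$\sigma_3/\sigma_2^3\to1$ and $x_j/\sigma_2\to c_j$ for each $j$. If
$\lambda_n\to\lambda$, then
$\MC(\bx,\sigma_2^{-1}+\lambda_n)\dto\bX^{\bc}(\lambda)$ in $\ell^2$.
\end{proposition}

This is stated in \cite{AL} for constant $\lambda_n$. For the general case,
stop at $\lambda-1$ and use the Feller property \cite[Proposition 5]{A} with
the scaling $\MC(\bx,q)=q^{-1/2}\MC(q^{1/2}\bx,1)$.

\subsection{The two-point operator}
Let $\tau_{xy}=\tau_t(x,y)$ be the probability that $x$ and $y$ are connected
in $G_t$. Write $\Sigma_p=\sum_\cC\psi(\cC)^p$, summed over components, and
\[
 h=\tau\psi,\qquad \chi=\ip{\psi,h}=\E\Sigma_2 .
\]
A superscript $S\subseteq V$ refers to $G_t-S$; rows of $\tau^S$ indexed by
$S$ are zero. Given that $\cC$ is a component, $G_t-\cC$ has its unconditioned
law. Hence $\Var\Sigma_p\le\E\Sigma_{2p}$. The BK inequality \cite{BK} gives
\begin{equation}\label{avoid}
 \tau_{xz}-\sum_{y\in S}\tau_{xy}\tau_{yz}\le\tau^S_{xz}\le\tau_{xz}.
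\end{equation}
It also gives the tree-graph inequalities \cite{AN}. Three vertices $x,y,z$
lie in one component with probability at most
$\sum_v\tau_{vx}\tau_{vy}\tau_{vz}$. For $p$ vertices the bound is the
corresponding sum over all trees with these $p$ leaves and internal degrees
three. All these facts hold in $G_t-S$ too.

With a dot for $d/dt$, we have
$\dot\tau_{xz}=\sum_{y,v}a_{yv}\P(x\leftrightarrow y,\ v\leftrightarrow z,\
y\not\leftrightarrow v)$. Conditioning on the component of $x$, and using
\eqref{avoid} and the three-point bound, gives
\begin{equation}\label{diff}
 \tau A\tau-\tau\Theta\tau\le\dot\tau\le\tau A\tau,
 \qquad\Theta:=\tau\circ(\tau A\tau).
\end{equation}
The upper bound also holds for $\tau^S$. As $\|A\|=1$, it implies
\begin{equation}\label{normgrow}
 \|\tau_t^S\|^{-1}\ge\|\tau_s^S\|^{-1}-(t-s)\qquad(s\le t).
\end{equation}

\section{Main results}

Limits are as $n\to\infty$, possibly along a subsequence, and whp means with
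probability tending to $1$. We write $w_{(j)}$ for the $j$th largest entry of
a vector $w$.

\subsection{The critical window}

\begin{theorem}\label{Tmain}
Assume \textup{(A1)--(A3)}. There are deterministic times $t_c\to1$ and vectors
$w\ge0$, with $\|w-\psi\|_2\to0$ and $r:=\|w\|_3\to0$, for which the following
holds. Suppose that $w_{(j)}/r\to c_j$ for each $j$, with $\bc$ admissible.
Let $\lambda\in\mathbb R$ and $t=t_c+(\lambda+o(1))r^2$, and list the
components $\cC_1,\cC_2,\dots$ of $G_t$ by decreasing weight. Then
\begin{equation}\label{main1}
 \bigl(r\psi(\cC_i)\bigr)_{i\ge1}\dto\bX^{\bc}(\lambda)\quad\text{in }\ell^2 .
\end{equation}
Moreover, for any deterministic vectors $f$ with $\|f\|_2\le1$,
\begin{equation}\label{main2}
 r^2\sum_i\bigl(f(\cC_i)-\ip{f,\psi}\psi(\cC_i)\bigr)^2\pto0 .
\end{equation}
In particular, if $\|\psi\|_1=\Omega(\sqrt n)$, then the ordered component
sizes, multiplied by $r/\|\psi\|_1$, converge in distribution to
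$\bX^{\bc}(\lambda)$ in $\ell^2$.
\end{theorem}

The last statement is the case $f=n^{-1/2}\mathbf1$. The limits $c_j$ always
exist along a subsequence, so the only case excluded is $\sum c_j^3=1$ with
$\sum c_j^2<\infty$. In that case the limiting process has an infinite
excursion for large $\lambda$.

In general $w$ is defined through the two-point function. In the cases of
most interest it may be replaced by the Perron vector.

\begin{theorem}\label{Texp}
In Theorem~\ref{Tmain} we may take $w=\psi$ in each of the following cases.
\begin{itemize}
\item[(a)] $\eps\le n^{-\beta}$. We may then take
$t_c=1+O\bigl(\sum_x\psi_x^2\|A_x\|_2^2\bigr)$.
\item[(b)] $\max_x\psi_x=O(\min_x\psi_x)$. We may then take $t_c=1+O(\eps^2)$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{Cexp}
Let $H_n$ be a $d$-regular graph on $n$ vertices, where $d=d(n)\to\infty$,
with second largest eigenvalue at most $(1-\gamma)d$. There is
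$p_c=(1+O(1/d))/d$ such that, for every $\lambda\in\mathbb R$, the ordered
component sizes of bond percolation on $H_n$ with
$p=p_c(1+\lambda n^{-1/3})$, divided by $n^{2/3}$, converge in distribution to
$\bX^{\mathbf0}(\lambda)$ in $\ell^2$. If $d/n^{1/3}\to\infty$, we may take
$p_c=1/d$.
\end{corollary}

\begin{proof}
Let $A$ be the adjacency matrix divided by $d$, and $p=1-e^{-t/d}$. Case (b)
applies, with $\psi=n^{-1/2}\mathbf1$, $\eps^2=1/d$, $r=n^{-1/6}$ and
$\bc=\mathbf0$.
\end{proof}

\subsection{The size of the giant component}
As in \cite{BJR}, let $\kappa$ be a symmetric non-negative integrable kernel
on a probability space, and let $\rho(c)$ be the survival probability of the
Poisson branching process with kernel $c\kappa$. For irreducible $\kappa$ this
is the limiting proportion of vertices in the giant component of
$G(n,c\kappa)$. Put $c_0=\|T_\kappa\|^{-1}$.

\begin{theorem}\label{Tconj}
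\textup{(i)} Let $\kappa$ be irreducible, with $0<c_0<\infty$. If $T_\kappa$
has an eigenfunction $\phi\in L^3$ with eigenvalue $\|T_\kappa\|$, then
\[
 \rho'_+(c_0)=2c_0^{-1}\,\frac{\int\phi\int\phi^2}{\int\phi^3}.
\]
Otherwise $\rho'_+(c_0)=0$.

\textup{(ii)} There is an irreducible kernel with $0<c_0\le1$ for which $\rho$
is not $C^2$ on any subinterval of $(1,\infty)$.
\end{theorem}

When $\sup_x\int\kappa(x,y)^2\,dy<\infty$, the slope formula and analyticity
away from $c_0$ are proved in \cite[Theorem 3.17]{BJR}. Both were conjectured
there to hold without that condition.

\section{Examples}\label{Sex}

\begin{example}[Dense graphs and bounded kernels]
Suppose that (A1) holds and $\max a_{xy}=O(1/n)$. Then
$\|\psi\|_\infty\le\eps=O(n^{-1/2})$, so $r$ has order $n^{-1/6}$,
$\|\psi\|_1$ has order $\sqrt n$, and $\bc=\mathbf0$. By
Theorem~\ref{Texp}(a), we obtain Aldous' limit with $t_c=1$. This includes
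percolation on any dense graphs with a relative spectral gap bounded below,
whether or not they converge.
\end{example}

\begin{example}[Power-law kernels]
Let $\kappa(x,y)=f(x,y)(xy)^{-a}$ on $(0,1]^2$, where $0\le a<1/2$ and $f$ is
symmetric, positive and continuous on $[0,1]^2$. Let $A$ be the matrix
$(\kappa(i/n,j/n)/n)_{i\ne j}$ divided by its largest eigenvalue.

The associated step kernels converge to $\kappa$ in $L^2$. The operator
$T_\kappa$ is compact, and its top eigenvalue is simple
\cite[Lemma 5.15]{BJR}. So (A1) holds, and the top eigenfunctions converge in
$L^2$ to the unit eigenfunction $\phi$ of $T_\kappa$. The eigenvalue equations
give $\phi(x)=x^{-a}F(x)$, with $F$ positive and continuous on $[0,1]$, and
$\psi_i\sim n^{-1/2}\phi(i/n)$ uniformly in $i$. Also $\|A_i\|_2=O(\psi_i)$.
Hence Theorem~\ref{Texp}(a) applies, and since $\|\psi\|_4^4\le r^4$ we may
take $t_c=1$. The orders of magnitude and the limits are as follows.
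\[
\begin{array}{c|c|c|c}
 &\text{width of window}&\text{component sizes}&c_j\\ \hline
 a<1/3&n^{-1/3}&n^{2/3}&0\\
 a=1/3&n^{-1/3}(\log n)^{2/3}&n^{2/3}(\log n)^{-1/3}&0\\
 a>1/3&n^{2a-1}&n^{1-a}&j^{-a}\bigl(\sum_ii^{-3a}\bigr)^{-1/3}
\end{array}
\]
For $f=1$ the last line is the regime studied in \cite{BHL2}.
\end{example}

\section{Two-point function lemmas}\label{Stwo}

Until the end of Section~\ref{Swindow}, we assume (A1)--(A3) and take $n$
large. The letter $C$ denotes constants depending only on those in the
hypotheses. We may assume that $\psi\ge n^{-11}$. To achieve this, add
$n^{-10}$ to each off-diagonal entry of $A$ and renormalize, decreasing $\beta$
and $\gamma$ slightly. This changes $A$, $\psi$ and the time scale by
$O(n^{-9})$, and whp adds no edge before time $2$.

Set
\begin{gather*}
 M=n^{\beta/100},\qquad\theta=\max\{\eps^{1/2},M^{-1/10}\},\qquad
 \bar t=1+\theta^2,\\
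 \ell=\lceil100\gamma^{-1}\log n\rceil,\qquad N=2(\ell+1)\bar t^{\,\ell+1}.
\end{gather*}
Since $\theta\to0$, we have $N=n^{o(1)}$. Thus
\[
 N^4\le\theta^2M,\qquad\|\psi\|_3\le\|\psi\|_\infty^{1/3}\le M^{-33}.
\]
Let $Z$ be binomial with parameters $\ell$ and $1/2$, independent of the
graph, and define
\[
 B=\E(\bar tA)^{Z+1},\qquad L=\E\sum_{k=0}^Z(\bar tA)^k,\qquad
 \bar L=\sum_{k=0}^\ell(\bar tA)^k .
\]
Then $0\le L\le\bar L$, $\bar L\psi\le N\psi$ and $\|\bar L\|\le N$.

An eigenvalue $\mu\in[-1,1-\gamma]$ of $A$ gives the eigenvalue
$\mu'=\bar t\mu((1+\bar t\mu)/2)^\ell$ of $B$, and $|\mu'|\le n^{-23}$. Hence
\begin{equation}\label{Bbound}
 B\le N_0\psi\psi^T,\qquad N_0:=\bar t^{\,\ell+1}+1/n\le N.
\end{equation}
The corresponding eigenvalue of $L$ is $(1-\mu')/(1-\bar t\mu)=1+O(|\mu|)$.
Write $LAL=K+N_1\psi\psi^T$, with $K\psi=0$ and $0\le N_1\le N^2$. Then
$K=A+AXA$ with $\|X\|\le C$, so
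\begin{equation}\label{Kbound}
 \|K\|\le C,\qquad\|K_x\|_2\le C\|A_x\|_2,\qquad|K_{xx}|\le C\|A_x\|_2^2 .
\end{equation}
The entries of $K$ may be negative. Finally, with $d(x,y)$ the distance in
$G_t$, put
\[
 P_{xy}=\P\bigl(Z<d(x,y)<\infty\bigr),\qquad g=h+M\psi .
\]

\begin{lemma}\label{Lstruct}
For $t\le\bar t$, the following hold in $G_t$, and also in $G_t-S$ for every
$S$.
\begin{itemize}
\item[(i)] $P\le\tau\le P+L$, \ $P\le N_0\psi h^T$, \ and
$h\le(N+N_0\chi)\psi$.
\item[(ii)] $\|P_x-h_x\psi\|_2\le C\theta g_x$ for every $x$.
\item[(iii)] $\|P-\chi\psi\psi^T\|_\HS$ and $\|\tau-\chi\psi\psi^T\|$ are at
most $C\theta(\chi+M)$.
\item[(iv)] $\tau A\tau\le K+2gg^T\le LAL+2gg^T$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\tau^{(k)}_{xy}=\P(d(x,y)=k)$. If $d(x,y)=k\ge1$, there is an edge $xz$
after whose removal $d(z,y)=k-1$. The Mecke formula for Poisson processes
therefore gives $\tau^{(k)}\le tA\tau^{(k-1)}$. It follows that
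\[
 \tau-P\le L,\qquad P\le B\tau,\qquad P\le B+\bar tAP .
\]
The first two inequalities and \eqref{Bbound} give (i).

Write $P_x=a\psi+p$ with $p\perp\psi$. By (i), $h_x-N\psi_x\le a\le h_x$. The
third inequality gives $0\le P_x\le\bar tAP_x+N\psi_x\psi$. Taking the inner
product with $P_x$, we get
\[
 a^2+\|p\|_2^2\le\bar ta^2+\bar t(1-\gamma)\|p\|_2^2+N\psi_xa .
\]
Thus $\frac\gamma2\|p\|_2^2\le\theta^2a^2+N\psi_xa\le2\theta^2g_x^2$, which
proves (ii).

By (ii), $\|P-h\psi^T\|_\HS\le C\theta\|g\|_2$. Since $P$ is symmetric,
$\|h-\chi\psi\|_2=\|(h\psi^T-\psi h^T)\psi\|_2\le C\theta\|g\|_2$. In
particular $\|g\|_2\le2(\chi+M)$. Together with $\|L\|\le N$, this gives
(iii).

For (iv), expand $(P+L)A(P+L)$. By (ii), $PAP\le(1+C\theta)gg^T$. By (i),
$LAP\le N^2\psi h^T\le\theta gg^T$, and likewise for its transpose. Finally,
$N_1\psi\psi^T\le\theta gg^T$.
\end{proof}

Integrating the upper bound in \eqref{diff}, we obtain
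\begin{equation}\label{major}
 \tau_t\le I+tK+2\int_0^tg_sg_s^T\,ds\le I+tK+\xi\xi^T,\qquad
 \xi:=\Bigl(2\int_0^tg_s^2\,ds\Bigr)^{1/2},
\end{equation}
and the same holds in $G_t-S$. For $G_t$ itself, put
\[
 m=\|g\|_3,\qquad\eta=\|\xi\|_3^2\le2\int_0^tm_s^2\,ds .
\]
If $\eta\le1$, then for $f\ge0$ and $x\in V$,
\begin{equation}\label{smooth}
 \|\tau f\|_3\le C\|f\|_2+\eta\|f\|_{3/2}\le C\|f\|_{3/2},\qquad
 \|(\tau-I)_x\|_3\le C\eps+\eta .
\end{equation}

\section{The approach to the window}\label{Sapproach}

Define
\[
 \omega=t+\chi^{-1}-1,\qquad\zeta=m^2/\chi,\qquad
 \nabla=\chi^{-2}\Bigl(\sum_xh_x^2\|A_x\|_2^2+\eta m^2+m^4\Bigr).
\]
Here $1+\omega$ is the current prediction for the critical time, and the
window will begin when $\zeta$ is of order $1$. Note that $\omega_0=0$ and
$\chi\ge1$.

\begin{lemma}\label{Lode}
If $t\le\bar t$ and $\eta\le1$, then
\begin{gather}
 \|h-\chi\psi\|_2^2\le C\omega\chi^2,\label{ode0}\\
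 |\dot\omega|=|1-\dot\chi/\chi^2|\le C(\omega+\nabla),\label{ode1}\\
 \|\dot h-\chi h\|_3\le C(\theta+\eta+\zeta)\chi m.\label{ode2}
\end{gather}
In particular, $\omega\ge0$, $\|h\|_2\le C\chi$ and
$\nabla\le C\eps^2+\eta\zeta+\zeta^2$.
\end{lemma}

\begin{proof}
We have $h\le\psi+tAh$. Taking the inner product with $h$, as in the proof of
Lemma~\ref{Lstruct}(ii), gives \eqref{ode0}. Hence
$\ip{h,Ah}=\chi^2(1+O(\omega))$. Next,
$\Theta\le(I+tK+\xi\xi^T)\circ(K+2gg^T)$, so
\begin{align*}
 \ip{h,\Theta h}\le{}&\sum_xK_{xx}h_x^2+t\sum_{x,y}K_{xy}^2h_xh_y
 +\ip{\xi h,K(\xi h)}\\
 &+2\ip{gh,(I+tK+\xi\xi^T)(gh)}.
\end{align*}
By \eqref{Kbound} and H\"older's inequality this is at most $C\chi^2\nabla$.
Now \eqref{diff} gives \eqref{ode1}.

By \eqref{diff} again, $|\dot h-\tau Ah|\le\tau\Theta h$.
Lemma~\ref{Lstruct} gives $h\le2N\chi\psi$ and
\[
 |\tau Ah-\chi h|\le|PAh-\chi h|+LAh\le C\theta\chi g .
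\]
Also $\Theta h\le f+2g\,\tau(g^2)$, where $f=(\tau\circ LAL)h$. Two
applications of \eqref{smooth} give
$\|\tau(g\,\tau(g^2))\|_3\le Cm^3=C\zeta\chi m$.

It remains to bound $\tau f$. The symmetric matrix $(I+tK)\circ LAL$ has
absolute row sums at most $C\max_x\|(LAL)_x\|_2\le C\theta$. The matrix
$\xi\xi^T\circ LAL$ has norm at most
$C\|\xi\|_\infty^2+N^2\|\xi\psi\|_2^2\le C\eta$. So \eqref{major} gives
$\|f\|_2\le C(\theta+\eta)\chi$. Since also $f\le LALh$, we conclude that
\[
 \tau f\le Pf+Lf\le2\|f\|_2\,g+2N^4\chi\psi\le C(\theta+\eta)\chi g.\qedhere
\]
\end{proof}

\begin{proposition}\label{Papproach}
There are a constant $\delta_0>0$, a time $t_c=1+o(\theta^2)$ and a vector
$w\ge0$, with $\|w-\psi\|_2\to0$ and $r^2:=\|w\|_3^2\le M^{-59}$, having the
following property. For each $\delta\in[\theta^{1/3},\delta_0]$ there is a
time $s(\delta)\le\bar t$ at which $\chi=\delta r^{-2}$. At this time,
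\begin{gather*}
 s(\delta)=t_c-\bigl(\delta^{-1}+O(\delta)\bigr)r^2,\qquad
 \|h/\chi-w\|_3\le C\delta r,\\
 \eta\le C\delta,\qquad\dot\chi\ge(1-C\delta^2)\chi^2 .
\end{gather*}
Moreover, $\dot\chi\ge\chi^2/2$ on $[0,s(\delta_0)]$.
\end{proposition}

\begin{proof}
Choose a small constant $\eta_0$, and then a much smaller constant $\zeta_0$.
Let $[0,t_2]$ be the largest subinterval of $[0,\bar t]$ starting at $0$ on
which $\eta\le\eta_0$ and $\zeta\le\zeta_0$. We first show that
$\zeta_{t_2}=\zeta_0$.

On $[0,t_2]$, Gronwall's inequality and \eqref{ode1} give
\begin{equation}\label{gron}
 \omega_t\le C\int_0^t\nabla_s\,ds .
\end{equation}
As $\nabla\le C\eps^2+2\zeta$, it follows that
$0.9\le\dot\chi/\chi^2\le1.1$. By Lemma~\ref{Lstruct}(i), $g\le2M\chi\psi$, so
$\zeta\le M^{-60}\chi$. Therefore
\[
 \int_0^{t_2}\zeta\,dt\le2\int_1^\infty\min\{1,M^{-60}\chi\}\chi^{-2}\,d\chi
 \le M^{-50}.
\]
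Thus $\omega\le C(\eps^2+M^{-50})=o(\theta^2)$, and
$t_2\le1+\omega_{t_2}<\bar t$.

Let $u=\|h\|_3$, an increasing function of $t$. Let $t_1$ be the first time
that $u=M\|\psi\|_3$, or $t_2$ if this is earlier. On $[0,t_1]$ we have
$m\le2M^{-32}$, so $\eta,\zeta\le M^{-60}$; hence $t_1<t_2$. On $[t_1,t_2]$ we
have $u\le m\le2u$, so \eqref{ode2} gives $\dot u\ge0.9\chi u$. Then
$u^2\chi^{-3/2}$ is increasing, and for $t_1\le s\le t\le t_2$,
\begin{equation}\label{zeta}
 \zeta_s\le4(\chi_s/\chi_t)^{1/2}\zeta_t,\qquad
 \int_{t_1}^t\zeta_s\chi_s\,ds\le C\zeta_t,\qquad
 \eta_t\le M^{-60}+C\zeta_t .
\end{equation}
In particular $\eta_{t_2}<\eta_0$, so $\zeta_{t_2}=\zeta_0$ as claimed.

Put $w_t=h_t/\chi_t$. Since $\dot w_t=(\dot h-\chi h)/\chi+\dot\omega h$,
Lemma~\ref{Lode} gives
\begin{equation}\label{wdot}
 \|\dot w_t\|_3\le C(\theta+\zeta_t)\chi_t\|w_t\|_3\qquad(t_1\le t\le t_2).
\end{equation}
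Let $s_*$ be the first time that $\zeta=\theta^{1/2}$, and define
\[
 w=w_{s_*},\qquad t_c=1+\omega_{s_*}.
\]
Then $s_*>t_1$, $\chi_{s_*}\ge M^{59}$ and $\chi_{s_*}r^2\le\theta^{1/2}$. By
\eqref{ode0}, $\|w-\psi\|_2\to0$.

On $[s_*,t_2]$ we have $\zeta\ge\theta^{1/2}/4$ by \eqref{zeta}. Hence
$m\sim u$, $\eta\le C\zeta$ and $|\dot\omega|\le C\zeta^2$. By \eqref{zeta}
and \eqref{wdot}, $\|w_t-w\|_3\le C\zeta_tr$, so
$\frac12\le\zeta/(\chi r^2)\le2$. Finally,
\[
 |t+\chi_t^{-1}-t_c|=|\omega_t-\omega_{s_*}|
 \le Cr^4\int_{s_*}^t\chi_s^2\,ds\le Cr^4\chi_t .
\]
The proposition follows with $\delta_0=\zeta_0/2$.
\end{proof}

We shall prove Theorem~\ref{Tmain} with this $t_c$ and $w$. First we identify
them in the two special cases.

\begin{proof}[Proof of Theorem~\ref{Texp}]
Changing $w$ by $o(r)$ in $\ell^3$, or $t_c$ by $o(r^2)$, does not affect the
limits in Theorem~\ref{Tmain}.

(a) Here $\eps\le M^{-100}$, $\theta=M^{-1/10}$ and $N_0\to1$. For
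$t\le t_0:=1-M^{-2}$ we have $\tau\le(I-tA)^{-1}$. So $h\le\psi/(1-t)$, the
entries of $\tau A\tau$ are at most $\eps M^4$, and
$\tau\Theta h\le M^{-90}\psi$. By \eqref{diff}, the function
$y=\min_xh_x/\psi_x\ge1$ satisfies $\dot y\ge y^2-M^{-90}$ almost everywhere.
Hence $h_x\sim\psi_x/(1-t)$ uniformly in $x$ and $t\le t_0$, and
$t_1<t_0<s_*$. Now integrate \eqref{wdot} over $[t_0,s_*]$. Using $\chi\le n$
and \eqref{zeta},
\[
 \|w-w_{t_0}\|_3\le C(\theta\log n+\theta^{1/2})\|w_{t_0}\|_3 ,
\]
so $\|w-\psi\|_3=o(r)$. Note also that $h\le C\chi\psi$ on $[0,s_*]$; for
$t\ge t_0$ this is Lemma~\ref{Lstruct}(i).

(b) Let $Q=(I+A)/2$. The matrix $Q^k-\psi\psi^T$ has norm at most
$(1-\gamma/2)^k$ on $\ell^2$, and at most $C$ on $\ell^\infty$. By the
Riesz--Thorin theorem, for some fixed $k$ its norm on $\ell^4$ is at most
$1/2$. Iterating $h\le\frac12\psi+\bar tQh$ gives
$h\le C\psi+\bar t^{\,k}Q^kh$, so $\|h\|_4\le C\chi n^{-1/4}$. Interpolating
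with \eqref{ode0}, we get $\|w_t-\psi\|_3=o(n^{-1/6})=o(\|\psi\|_3)$ uniformly
on $[0,s_*]$.

In both cases $m\le C(\chi+M)r$ on $[0,s_*]$, so $\eta\le C(\chi+M^2)r^2$. The
last two terms of $\nabla$ thus contribute at most
$Cr^4(\chi_{s_*}+M^4)=o(r^2)$ to \eqref{gron}. The first term gives the stated
bounds on $t_c$.
\end{proof}

\section{Component weights below the window}\label{Sweights}

From now on, suppose that $w_{(j)}/r\to c_j$ for each $j$, with $\bc$
admissible.

\begin{lemma}\label{Lweights}
Let $\delta=\delta(n)\to0$ with $\delta\ge\theta^{1/3}$. At time $s(\delta)$
we have $m\sim\chi r$, so $m^2\sim\delta\chi$, and
\[
 \Sigma_2=\chi+o_p(m^2),\qquad\Sigma_3/m^3\pto1,\qquad
 \psi(\cC_j)/m\pto c_j\quad\text{for each }j.
\]
\end{lemma}

\begin{proof}
Number the vertices so that $h_1\ge h_2\ge\dots$. By
Proposition~\ref{Papproach}, $m\sim\|h\|_3\sim\chi r$ and $h_j/m\to c_j$. Let
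$J=\{1,\dots,k\}$, where $k=\lfloor\delta^{-1/10}\rfloor$. Write
\[
 \Sigma_p=Q_p+\Sigma_p^J-R_p ,
\]
where $Q_p$ is the contribution to $\Sigma_p$ of the components meeting $J$,
and $R_p$ is the contribution to $\Sigma_p^J$ of the components of $G_t-J$
adjacent to $J$.

\smallskip\emph{Components meeting $J$.}
By the three-point bound and \eqref{smooth}, the weight of the component of
$j$ has mean $h_j$ and variance at most
$\sum_{v\ne j}\tau_{jv}h_v^2\le C\delta m^2$. Two vertices of $J$ are connected
with probability at most $Ck^2\delta$. It follows that
\[
 \E\Bigl|Q_2-\sum_{j\in J}h_j^2\Bigr|=o(m^2),\qquad
 Q_3=\sum_{j\in J}h_j^3+o_p(m^3).
\]
A pair counted in $R_2$ is joined to $J$ through a branch point outside $J$.
So $\E R_2\le\sum_{j\in J}\sum_{v\notin J}\tau_{jv}h_v^2=o(m^2)$, and
$R_3\le R_2^{3/2}=o_p(m^3)$.

\smallskip\emph{Concentration off $J$.}
Since $\|h^J\|_\infty\le k^{-1/3}m$, \eqref{smooth} gives
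$\|\tau((h^J)^2)\|_3=o(m^2)$. It also gives
$\|\tau(ff')\|_3\le C\|f\|_3\|f'\|_3$ for $f,f'\ge0$. Consider a tree in the
tree-graph bound for $\E\Sigma_p^J$, where $p=4$ or $6$. Some internal vertex
is adjacent to two leaves. Root the tree at a different internal vertex, apply
these two estimates from the leaves inwards, and use H\"older's inequality at
the root. This gives $\E\Sigma_p^J=o(m^p)$.

Consequently $\Var\Sigma_2^J=o(m^4)$, $\Var\Sigma_3^J=o(m^6)$, and the largest
weight of a component missing $J$ is $o_p(m)$. This proves the claims about
$\Sigma_2$ and $\psi(\cC_j)$. It remains to show that
$\E\Sigma_3^J=\sum_{x\notin J}h_x^3+o(m^3)$.

\smallskip\emph{The third moment.}
The upper bound is the three-point bound. For the lower bound, consider the
event that $z_1,z_2,z_3$ lie in three different components
$\cD_1,\cD_2,\cD_3$ of $G_t-J-x$, each adjacent to $x$. For given
$z_1,z_2,z_3$ this holds for at most one $x$. Reveal the $\cD_i$, with their
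edges to $x$, in turn. At each step apply \eqref{avoid} in $G_t-J$, with $S$
the union of the earlier components. Given these, the probability that $\cD_i$
contains $y$ and is adjacent to $x$ is at most
$\sum_{v\ne x}\tau_{xv}\tau_{vy}\tau_{vz_i}$. Summing over $z_1,z_2,z_3$ with
weights $\psi$, we obtain
\begin{equation}\label{third}
 \E\Sigma_3^J\ge\sum_{x\notin J}(h_x^J-\psi_x)^3-3\sum_xh_x\ip{f_x,\tau f_x},
 \qquad f_x:=(\tau-I)_x\,h .
\end{equation}
Outside $J$ we have $0\le h-h^J\le\sum_{j\in J}h_j(\tau-I)_j$, which has
$\ell^3$ norm at most $Ck\delta m$. So the first sum in \eqref{third} is
$\sum_{x\notin J}h_x^3+o(m^3)$.

For the second, put $\bar f_x=(tK_x+\xi_x\xi)h\ge f_x$. By \eqref{major},
$\ip{f_x,\tau f_x}\le C\|\bar f_x\|_2^2+\ip{\xi,\bar f_x}^2$. Here
\[
 \sum_xh_x\|\bar f_x\|_2^2\le C\sum_{x,y}K_{xy}^2h_xh_y^2
 +2\|\xi h\|_2^2\sum_xh_x\xi_x^2\le C(\eps^2+\eta^2)m^3 .
\]
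The vector $(\ip{\xi,\bar f_x})_x=(tK+\xi\xi^T)(\xi h)$ has $\ell^3$ norm at
most $C\eta^{1/2}m$. So the second sum in \eqref{third} is $O(\delta m^3)$.
\end{proof}

\section{Merging rates}\label{Srates}

In this section $\delta\in(0,\delta_0]$ is fixed, and unless stated otherwise
we work at time $s=s(\delta)$. The \emph{mass} of a component is
$x_\cC=r\psi(\cC)$. Note that $\|\tau\|\sim\chi=\delta r^{-2}$, by
Lemma~\ref{Lstruct}(iii).

Let $\Lambda\to\infty$ with $\Lambda\le M$. Colour each vertex $y$ green
independently with probability $1-e^{-\Lambda r\psi_y}$. A component is
\emph{green} if it contains a green vertex. Let $S$ be the union of the green
components. Given the colouring and the green components, $G_t-S$ has its
unconditioned law for every $t\ge s$. Write $\tau=\tg+\tn$ according to
whether the common component is green or not, so that $\tn=\E\tau^S$.

\begin{lemma}\label{Ldust}
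We have $\|\tn\|\le\E\|\tau^S\|=o(r^{-2})$. Moreover, if $\alpha\to0$, then
\begin{equation}\label{dust}
 \E\sum_{\cC:\,x_\cC\le\alpha}x_\cC^2\to0 .
\end{equation}
Hence the ordered sequence of masses is tight in $\ell^2$.
\end{lemma}

\begin{proof}
Let $\delta'=\max\{\theta^{1/3},\Lambda^{-1/4}\}$. Primes refer to the earlier
time $s'=s(\delta')$, to which Lemma~\ref{Lweights} applies. Let
$y_1\ge y_2\ge\dots$ be those of the ratios $\psi(\cC')/m'$ that are at least
$\delta'^2$. There are $O_p(\delta'^{-5})$ of them. Each corresponding
component fails to be green with probability at most $e^{-1/(2\delta')}$, so
whp all are green.

The other components contribute $O_p(\delta'm'^3)$ to $\Sigma_3'$. Thus
$\sum_iy_i^3\pto1$ and $y_j\pto c_j$. This forces $\sum_iy_i^2\pto\infty$. That
is clear if $\bc\notin\ell^2$. If $\sum c_j^3<1$, use
$\sum_{i\ge j}y_i^2\ge y_j^{-1}\sum_{i\ge j}y_i^3$ and let $j\to\infty$.

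Given $S'$, the contribution to $\Sigma_2'$ from outside $S'$ has mean
$\chi_{s'}^{S'}$. Its variance is at most
$3\ip{h'^2,\tau'(h'^2)}\le Cm'^4$. Since $\Sigma_2'=\chi'+o_p(m'^2)$, we deduce
that $(\chi'-\chi_{s'}^{S'})/m'^2\pto\infty$. By Lemma~\ref{Lstruct}(iii),
$\|\tau_{s'}^{S'}\|\le\chi_{s'}^{S'}+o(m'^2)$. As $m'\sim\chi'r$, it follows
that
\[
 r^{-2}\bigl(\|\tau_{s'}^{S'}\|^{-1}-1/\chi'\bigr)\pto\infty .
\]
Now $s-s'\le1/\chi'+O(r^2)$ and $S'\subseteq S$. So \eqref{normgrow} gives
$\|\tau_s^S\|\le\|\tau_s^{S'}\|=o_p(r^{-2})$. Since $r^2\|\tau_s^S\|$ is
bounded, it tends to $0$ in mean.

For \eqref{dust}, take $\Lambda=\min\{M,1/\alpha\}$. A component of mass at
most $\alpha$ is then not green with probability at least $1/e$, so the
expectation is at most $er^2\|\tn\|$. Tightness follows because
$\E\sum x_\cC^2=\delta$.
\end{proof}

From now on take $\Lambda=M$. Distinct components $\cC,\cD$ merge at rate
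$\Delta_{\cC\cD}=\ip{\mathbf1_\cC,A\mathbf1_\cD}$. Put
\[
 e_{\cC\cD}=|\Delta_{\cC\cD}-\psi(\cC)\psi(\cD)| .
\]
Sums below are over ordered pairs of distinct components, and
$\sum^{\mathrm{gr}}$ is restricted to pairs that are both green.

\begin{lemma}\label{Lrates}
For deterministic symmetric matrices $Y\ge0$,
\begin{equation}\label{square}
 \E\sum\nolimits^{\mathrm{gr}}\ip{\mathbf1_\cC,Y\mathbf1_\cD}^2
 \le(1+o(1))\|Y\|^2\chi^2 .
\end{equation}
Moreover, $r^4\sum^{\mathrm{gr}}e_{\cC\cD}^2\pto0$.
\end{lemma}

\begin{proof}
Suppose that two vertices of a green component are joined by a path of length
at most $\ell$. Then some vertex of this path is joined to a green vertex by
edges not on the path. Hence
$\tg\le P+\Lambda r\bar L\operatorname{diag}(h)\bar L$. The last term has
Hilbert--Schmidt norm at most $MrN^2\|h\|_2=o(\chi)$. By
Lemma~\ref{Lstruct}(iii),
\begin{equation}\label{tg}
 0\le\tg\le\chi\psi\psi^T+R,\qquad\|R\|_\HS=o(\chi).
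\end{equation}
Conditioning on $\cC$, the left side of \eqref{square} is at most
$\Tr(\tg Y\tg Y)$. This proves \eqref{square}.

\smallskip\emph{An approximate product formula.}
For deterministic $\varphi\ge0$, the pairs that are not both green contribute
at most
\[
 2\ip{\varphi,\tn(A+\psi\psi^T)\tau\varphi}=o(\chi^2)\|\varphi\|_2^2
\]
to $\E\sum(\Delta_{\cC\cD}+\psi(\cC)\psi(\cD))\varphi(\cC)\varphi(\cD)$, by
Lemma~\ref{Ldust}. We also have
\[
 \E\sum\Delta_{\cC\cD}\psi(\cC)\psi(\cD)=\dot\chi,\qquad
 \E\sum\varphi(\cC)^2\varphi(\cD)^2\le\ip{\varphi,\tau\varphi}^2 .
\]
Expanding the square, and using \eqref{square} with $Y=A$ and
Proposition~\ref{Papproach},
\[
 \E\sum\nolimits^{\mathrm{gr}}e_{\cC\cD}^2\le2\chi^2-2\dot\chi+o(\chi^2)
 \le(C\delta^2+o(1))\chi^2 .
\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{approx}
 \E\sum e_{\cC\cD}\,\varphi(\cC)\varphi(\cD)
 \le(C\delta+o(1))\chi^2\|\varphi\|_2^2 .
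\end{equation}

\smallskip\emph{Removing the term $C\delta$.}
Fix $\delta'<\delta$, and let $s'=s(\delta')$ and $\chi'=\delta'r^{-2}$. Both
$\Delta_{\cC\cD}$ and $\psi(\cC)\psi(\cD)$ are additive in each argument. So
$e_{\cC\cD}\le\sum e_{\cB\cB'}$, summed over the components $\cB\subseteq\cC$
and $\cB'\subseteq\cD$ of $G_{s'}$.

Condition only on $\cB$ and $\cB'$ being components of $G_{s'}$, and let $\cC$
and $\cD$ be the components of $G_s$ containing them. If $\cC\ne\cD$, each
vertex of $\cC\setminus\cB$ is reached from $\cB$ by an edge arriving in
$(s',s]$, followed by a path in $G_s-\cB-\cB'$. The same holds for $\cD$, using
disjoint edges. By the BK inequality, the conditional mean of
$\psi(\cC)\psi(\cD)\mathbf1[\cC\ne\cD]$ is at most
$\varphi(\cB)\varphi(\cB')$, where
\[
 \varphi=\psi+(s-s')Ah_s,\qquad\|\varphi\|_2\le C\chi/\chi' .
\]
Applying \eqref{approx} at time $s'$, we get
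$\E\sum e_{\cC\cD}\psi(\cC)\psi(\cD)\le(C\delta'+o(1))\chi^2$. As $\delta'$ was
arbitrary,
\begin{equation}\label{exact}
 \E\sum r^2e_{\cC\cD}\,x_\cC x_\cD\to0 .
\end{equation}

\smallskip\emph{Small components.}
Call a component \emph{small} if its mass is at most $\alpha$. If
$\alpha\to0$ slowly enough, then by \eqref{exact} the pairs with no small
member contribute $o_p(1)$ to $r^4\sum^{\mathrm{gr}}e_{\cC\cD}^2$. Over the
remaining pairs, $\sum x_\cC^2x_\cD^2\pto0$ by \eqref{dust}. Let $\ts_{xy}$ be
the probability that $x$ and $y$ lie in one small green component. By
\eqref{tg} and \eqref{dust},
\[
 \|\ts\|_\HS^2\le\Tr(\ts\tg)\le\chi\ip{\psi,\ts\psi}+o(\chi^2)=o(\chi^2).
\]
So the sum of $\Delta_{\cC\cD}^2$ over the remaining green pairs has mean at
most $2\Tr(\ts A\tg A)=o(r^{-4})$. This completes the proof.
\end{proof}

\section{The critical window}\label{Swindow}

For a non-negative vector $\bx\in\ell^2$ and a non-negative Hilbert--Schmidt
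matrix $\Gamma$, define
\[
 \Phi(\bx,\Gamma)=\sum_{l\ge0}\ \sum_{i_0,\dots,i_l\text{ distinct}}
 x_{i_0}\Gamma_{i_0i_1}\cdots\Gamma_{i_{l-1}i_l}x_{i_l}.
\]

\begin{lemma}\label{Lcont}
The function $\Phi$ is finite, and is jointly continuous for the $\ell^2$ and
Hilbert--Schmidt norms.
\end{lemma}

\begin{proof}
The term of each length $l$ is a bounded multilinear form. Given $\Gamma$,
choose $k$ so that, throughout a neighbourhood of $\Gamma$, the block with
both indices exceeding $k$ has norm at most $1/2$. A path has at most $2k$
steps outside this block. So the term of length $l$ is at most
$\|\bx\|_2^2\sum_{j\le2k}\binom lj\|\Gamma\|^j2^{j-l}$, and the series
converges locally uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Fix $\delta$ so small that $s=s(\delta)<t$, and write $t-s=qr^2$. Then $q$ is
bounded, and $t\le\bar t$. Let $S$ be the union of the green components of
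$G_s$.

\smallskip\emph{Connections outside $S$.}
We claim that there is a deterministic symmetric matrix $Y\ge0$ with
\begin{equation}\label{Y}
 \|Y\|=o(r^{-2}),\qquad\tau_t^S\le Y\quad\text{whp}.
\end{equation}
By Lemma~\ref{Ldust} and \eqref{normgrow}, $\chi_t^S=o_p(r^{-2})$. Choose
$\delta'\to0$, with $\delta'\ge\theta^{1/3}$, so slowly that whp
$\chi_t^S\le\chi':=\delta'r^{-2}$. Let $s'=s(\delta')$, so that
$t-s'\le2/\chi'$. On the event just described, Lemma~\ref{Lstruct}(iv) and
$K\psi=0$ give $\dot g^S\le2(\chi^S+M)g^S\le4\chi'g^S$ on $[s',t]$. Hence
$g_v^S\le Cg_{v\wedge s'}$ for all $v\le t$. By \eqref{major} we may take
\[
 Y=I+tK+C\int_0^tg_{v\wedge s'}\,g_{v\wedge s'}^T\,dv ,
\]
which has norm at most $C(\chi'+M^2)$. This proves \eqref{Y}.

\smallskip\emph{Coupling with the coalescent.}
Condition on the colouring and the green components of $G_s$. Let $\bx$ list
their masses in decreasing order. For distinct green $\cC,\cD$, set
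\begin{gather*}
 \Gamma^1_{\cC\cD}=qx_\cC x_\cD,\qquad
 \Gamma^0_{\cC\cD}=\min\{qr^2\Delta_{\cC\cD},\Gamma^1_{\cC\cD}\},\\
 \Gamma_{\cC\cD}=qr^2\Delta_{\cC\cD}+q^2r^4\ip{\mathbf1_\cC,AYA\mathbf1_\cD},
 \qquad\hat x_\cC=x_\cC+qr^3(AY\psi)(\cC),
\end{gather*}
with all diagonal entries zero. By Lemma~\ref{Lrates} and \eqref{Y}, both
$\|\Gamma^0-\Gamma^1\|_\HS$ and $\|\Gamma-\Gamma^1\|_\HS$ tend to $0$ in
probability. Also $\E\|\hat\bx-\bx\|_2^2\le q^2r^6\|Y\|^2\|\tau_s\|\to0$. The
pair $(\bx,\Gamma^1)$ is tight by Lemma~\ref{Ldust}. So Lemma~\ref{Lcont} gives
\begin{equation}\label{close}
 \Phi(\hat\bx,\Gamma)-\Phi(\bx,\Gamma^0)\pto0,\qquad
 \Phi(\bx,\Gamma^1)-\Phi(\bx,\Gamma^0)\pto0 .
\end{equation}

Thin the edges arriving in $(s,t]$ to obtain a graph $\cG_0$ on the green
components, with independent Poisson numbers of edges of means $\Gamma^0$. Add
independent edges to obtain $\cG_1\supseteq\cG_0$ with means $\Gamma^1$. Let
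$\bX_0$, $\bX_1$ and $\bX$ be the ordered component masses of $\cG_0$, $\cG_1$
and $G_t$. Then $\bX_1$ has the law of $\MC(\bx,q)$.

Consider a path in $G_t$, with each green component contracted to a point.
Either it avoids $S$, or it visits a sequence of distinct green components. In
the second case, consecutive ones are linked by a new edge, or by two new
edges and a path in $G_t-S$. Each end of the path either lies in a green
component, or is linked to one by a path in $G_t-S$ and a new edge. When
$\tau_t^S\le Y$, the BK inequality bounds the mass-weighted probabilities of
these routes by the corresponding terms in the expansion of
$\Phi(\hat\bx,\Gamma)$. The routes lying within $\cG_0$ correspond to the
terms of $\Phi(\bx,\Gamma^0)$. Thus $\|\bX\|_2^2-\|\bX_0\|_2^2$ has conditional
mean at most
\[
 r^2\|Y\|+\Phi(\hat\bx,\Gamma)-\Phi(\bx,\Gamma^0).
\]
Similarly, $\|\bX_1\|_2^2-\|\bX_0\|_2^2$ has conditional mean at most
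$\Phi(\bx,\Gamma^1)-\Phi(\bx,\Gamma^0)$.

The partial sums of $\bX$ dominate those of $\bX_0$. Summation by parts, as in
\cite[Lemma 17]{A}, gives $\|\bX-\bX_0\|_2^2\le\|\bX\|_2^2-\|\bX_0\|_2^2$, and
likewise for $\bX_1$. By \eqref{close}, we conclude that
$\|\bX-\bX_1\|_2\pto0$.

\smallskip\emph{Proof of \eqref{main2}.}
We may assume that $f\perp\psi$. For green $\cC$, put
$y_\cC=r|f(\cC)|+qr^3(AY|f|)(\cC)$. By Lemma~\ref{Lstruct}(iii),
$\E\|\mathbf y\|_2^2\le2r^2\ip{f,\tau_sf}+o(1)\to0$. The same path count bounds
the conditional mean of $r^2\sum_if(\cC_i)^2$ by
$r^2\|Y\|+\Phi(\mathbf y,\Gamma)$. This tends to $0$ in probability by
Lemma~\ref{Lcont}.

\smallskip\emph{Proof of \eqref{main1}.}
So far $\delta$ has been fixed. Now let $\delta=\delta(n)\to0$, with
$\delta\ge\theta^{1/3}$, so slowly that still $\|\bX-\bX_1\|_2\pto0$, and
$r^2\|\tn\|=o(\delta^2)$. The squared masses of the components that are not
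green then sum to $o_p(\delta^2)$. Since $rm\sim\delta$, Lemma~\ref{Lweights}
shows that $\bx$ satisfies
\[
 \sigma_2=\delta+o_p(\delta^2),\qquad\sigma_3/\delta^3\pto1,\qquad
 x_j/\delta\pto c_j .
\]
By Proposition~\ref{Papproach},
$q=\delta^{-1}+\lambda+o(1)=\sigma_2^{-1}+\lambda+o_p(1)$.
Proposition~\ref{PAL}, applied conditionally on $\bx$, gives
$\bX_1\dto\bX^{\bc}(\lambda)$. Hence $\bX\dto\bX^{\bc}(\lambda)$.
\end{proof}

\section{The size of the giant component}\label{Sconj}

In this section norms refer to the probability space carrying $\kappa$, and
$T=T_\kappa$.

\begin{proof}[Proof of Theorem~\ref{Tconj}(i)]
Scale so that $\|T\|=1$, and let $\eps\downarrow0$. Let $f(x)$ be the survival
probability from type $x$ for the kernel $(1+\eps)\kappa$. By
\cite[Theorem 6.2]{BJR}, almost everywhere $0<f<1$ and
\begin{equation}\label{fixed}
 (1+\eps)Tf=-\log(1-f)=:f+R .
\end{equation}
Taking $L^2$ norms gives $\int(2fR+R^2)\le3\eps\int f^2$. Since $R\ge f^2/2$,
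this implies $\|f\|_3\le3\eps$. Since $R^{3/2}\le3(fR+R^2)$, it also implies
that $R/\eps^2$ is bounded in $L^{3/2}$.

Pass to a subsequence along which $F=f/\eps$ converges weakly in $L^3$, to
$F_0$ say. By \eqref{fixed}, $TF_0=F_0$, and
$\rho(1+\eps)/\eps\to\int F_0$. If there is no eigenfunction in $L^3$, then
$F_0=0$, as required.

Otherwise, the eigenfunction is unique up to a scalar and may be taken
positive. (The argument in \cite[Lemma 5.15]{BJR} for this uses only
irreducibility and boundedness of $T$.) So $F_0=a\phi$, where $\phi>0$ and
$\int\phi^2=1$. Let $T_k$ be the compact operator with kernel
$\kappa\wedge k$. Then $F\ge T_kF-R/\eps$, and the right side tends to
$T_kF_0$ in $L^1$. As $T_kF_0\uparrow F_0$ and $\int F\to\int F_0$, we obtain
$F\to F_0$ in $L^1$. Hence $R/\eps^2\to F_0^2/2$ in measure, and so weakly in
$L^{3/2}$. Integrating \eqref{fixed} against $\phi$ gives
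$\int\phi F=\int\phi R/\eps^2$, so $a=\frac12a^2\int\phi^3$.

It remains to exclude $a=0$. Let $v=f/(f+R)\in[1-f,1]$. For $k\ge0$, the
inequality $2k(x)k(y)\le k(x)^2f(y)/f(x)+k(y)^2f(x)/f(y)$ and \eqref{fixed}
give $(1+\eps)\ip{k,Tk}\le\int k^2/v$. Take $k=v\phi$, and put
$D=\int(1-v)\phi^2$. Since $\kappa\ge0$, we have $\ip{k,Tk}\ge1-2D$. Thus
$(1+\eps)(1-2D)\le1-D$, and
\[
 \int F\phi^2\ge D/\eps\ge1/(1+2\eps).
\]
So $a>0$, and $a=2/\int\phi^3$ along every subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tconj}(ii)]
We use a finite measure; normalizing it, and rescaling $\kappa$ accordingly,
only multiplies $\rho$ by a constant. Enumerate the rationals greater than $1$
as $b_1,b_2,\dots$. Take types $0,1,2,\dots$, with masses $\mu_0=1$ and
$0<\mu_k\le2^{-k}$. Set $\kappa(0,0)=1$, $\kappa(k,k)=1/(b_k\mu_k)$ and
$\kappa(0,k)=\kappa(k,0)=\eps_k\in(0,1]$, with all other values zero. This
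kernel is integrable and irreducible, and $1\le\|T\|<\infty$.

Let $\rho_k$ correspond to the restriction to types $0,\dots,k$. It is
analytic on $(1,\infty)$ by \cite[Theorem 3.17]{BJR}. We choose $\mu_k$,
$0<d_k<\min\{1/k,b_k-1\}$ and $\eps_k$ inductively so that
\begin{equation}\label{second}
 \rho_k(b_j+d_j)-2\rho_k(b_j)+\rho_k(b_j-d_j)>jd_j^2\qquad(j\le k).
\end{equation}
With $\eps_k=0$ we would have
$\rho_k(c)=\rho_{k-1}(c)+\mu_k\rho_0(c/b_k)$, where $\rho_0$ is the survival
function of the single-type Poisson process. For small $\mu_k$ the
inequalities with $j<k$ persist. The derivative jumps upwards at $b_k$, so the
inequality with $j=k$ holds for small $d_k$. Survival probabilities are
continuous under monotone limits of kernels \cite[Theorem 6.4]{BJR}, so
\eqref{second} also holds for some $\eps_k>0$.

By the same theorem, $\rho_k\to\rho$ pointwise. So $\rho$ satisfies
\eqref{second}, with weak inequality, for every $j$. Every interval in
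$(1,\infty)$ contains infinitely many $b_j$, and the result follows.
\end{proof}

\section{Further remarks}

Some condition like (A1) is needed. Two disjoint copies of a critical graph
give two independent coalescents, and the uniformly grown graph of
\cite[Section 16.1]{BJR} has a transition of infinite order. We have not
determined how quickly the gap may tend to zero; in particular, the hypercube
theorem of \cite{BBN} is not a special case of ours.

Since $d$ may grow arbitrarily slowly in Corollary~\ref{Cexp}, the law of the
rescaled component sizes on an expander of large fixed degree is close to
Aldous' law, uniformly in $n$. We have not proved an exact limit theorem for
fixed $d$. We expect one to hold, with scaling constants depending on the
graph, whenever $d$ is large in terms of $\gamma$.

\end{document}
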